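\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}

\title[Jerison's Harnack inequality]{On the ground state of a convex domain: Jerison's Harnack inequality up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{First Dirichlet eigenfunction, convex domains, log-concavity, Harnack inequality, heat kernel}
\subjclass[2020]{35J05; 35B45, 35K08, 52A20, 60J60}

\begin{document}

\begin{abstract}
Let $u$ be the first Dirichlet eigenfunction of a bounded convex domain of $\R^N$. Jerison conjectured that the Hessians of $\log u$ at any two points of the set $\{u>\frac12\max u\}$ are comparable, with a constant depending only on $N$. We prove this for every convex domain when $N\le5$, with no assumption of symmetry or regularity, and we determine the Hessian up to constants from the John ellipsoid of a superlevel set.

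The same inequality follows for Schr\"odinger operators with convex Lipschitz potentials in dimension at most four. An example shows that neither range of dimensions can be enlarged.
\end{abstract}

\maketitle

\section{Introduction}
Given a bounded convex domain $\Omega\subset\R^N$, let $u$ be the positive solution of
\[
\Delta u+\lambda u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \max u=1,
\]
where $\lambda$ is the first eigenvalue, and set $w=-\log u$.

Brascamp and Lieb \cite{BL} proved that $w$ is convex. Jerison \cite{Je} conjectured a quantitative form of this fact: there is a constant $C$, depending only on $N$, such that
\begin{equation}\label{H}
D^2w(x)\le C\,D^2w(y),\qquad x,y\in\{u>1/2\},
\end{equation}
in the sense of quadratic forms. The difficulty lies in the eccentricity. The set $\{u>1/2\}$ may have $N$ very different lengths $L_1\ge\dots\ge L_N$. Interior estimates bound all the second derivatives of $w$ by $CL_N^{-2}$, whereas \eqref{H} requires the bound $CL_1^{-2}$ in the longest direction.

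In the plane, the size of the superlevel sets of $u$ was found by Grieser and Jerison \cite{GJ}. The work closest to ours is by Beck \cite{Be2}. Again for $N=2$, he proved sharp estimates for the second derivatives of $u$ near its maximum, and deduced that $u$ is concave in a whole superlevel set. In higher dimension, the shape of the level sets is described in \cite{Be1} for a class of three-dimensional domains, and anisotropic $L^2$-estimates for $\nabla u$ are proved in \cite{Be3}. Lower bounds for $D^2w$ can be found in \cite{AC,KST}, and stronger concavity properties of $u$ in \cite{CF,QSW,PPC}. These results do not give the upper bound which \eqref{H} requires.

Our main result, Theorem \ref{main}, is that \eqref{H} holds for all bounded convex domains when $N\le5$. More precisely, let $L_1\ge\dots\ge L_N$ be the semi-axes of the John ellipsoid of $\{w\le1\}$, and take coordinates along its axes. Then, for every $M\ge1$,
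\begin{equation}\label{two}
\frac1C\sum_{m=1}^N\frac{\xi_m^2}{L_m^2}\le D^2w(x)\xi\cdot\xi\le C\sum_{m=1}^N\frac{\xi_m^2}{L_m^2},\qquad x\in\{w\le M\},\ \ \xi\in\R^N,
\end{equation}
where $C$ depends only on $M$. A short example shows that \eqref{H} fails for $N\ge6$, so the theorem covers every dimension in which the conjecture is true.

The proof treats each length scale $r$ separately. By the Pr\'ekopa--Leindler inequality, the logarithm of the heat kernel at time $r^2$ is almost affine along a long segment through a typical point. A covering argument produces such a segment within distance $Cr$ of a prescribed point. This entails a loss for each direction which lies between the direction of the segment and the shortest one. There are at most three such directions when $N\le5$, and then the losses are summable over the dyadic scales. Finally, we read the equations for the Hessians as Hamilton--Jacobi--Bellman equations, and add up the scales by concatenating the corresponding controls.

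Section \ref{s2} contains the estimates for the heat kernel, and Section \ref{s3} the proof of \eqref{two}. In Section \ref{s4} we consider convex potentials and give the example. A covering lemma and a parabolic Harnack inequality are deferred to the appendix.

\begin{notation}
We set $K_M=\{w\le M\}$, where always $M\ge1$, and $u=0$, $w=+\infty$ outside $\Omega$. Further,
\[
Q_r=\prod_{m=1}^N[-(r\wedge L_m),r\wedge L_m],\quad Q=Q_{L_1},\quad v(r)=\prod_{m=1}^N(r\wedge L_m),\quad \|\xi\|=\max_m\frac{|\xi_m|}{L_m}.
\]
The canonical basis is $(e_m)$, Euclidean balls are denoted by $B_r(x)$, and $|E|$ is the Lebesgue measure of $E$. We write $D^2f(y)[Z]=D^2f(y)Z\cdot Z$ and
\[
\delta_Zf(y)=\tfrac12\big(f(y+Z)+f(y-Z)\big)-f(y).
\]
If $f$ is convex, then $\delta_Zf(y)$ is a nonnegative, even and convex function of $Z$, so that $\delta_{\theta Z}f\le\theta\delta_Zf$ for $\theta\in[0,1]$. The positive constants $c,C$, and those implicit in $\asymp$, depend only on $N$, $M$ and on parameters named in the statements. Constants which may depend on $\Omega$ are written $C_\Omega$.
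\end{notation}

\section{Heat kernel estimates}\label{s2}
Until Theorem \ref{main}, and in the appendix, we assume that $N\ge2$ and that $\partial\Omega$ is smooth. We use the above coordinates, with the origin at the maximum point of $u$.

\subsection{Preliminary results}
By John's lemma, $z_0+N^{-1/2}Q\subset K_1\subset2NQ$ for some $z_0$. Convexity then gives $w(y)\ge\|y\|/(2N)-1$. Hence, for all $r>0$, $z\in\R^N$ and $x\in K_M$,
\begin{equation}\label{vol}
\int_{B_r(z)}u\,dy\le Cv(r),\qquad B_r(x)\cap K_M\subset x+CQ_r .
\end{equation}

Let $k_t$ be the kernel of $e^{t(\Delta+\lambda)}$ with Dirichlet conditions, and let $F_t=-\log k_t$. The probability that a Brownian bridge stays in $\Omega$ is a log-concave function of its endpoints, by Pr\'ekopa's theorem (see \cite{BL}). Therefore
\begin{equation}\label{cvx}
(y,y')\mapsto F_t(y,y')-\frac{|y-y'|^2}{4t}\quad\text{is convex.}
\end{equation}

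We use the ground state transform (see \cite{DS}). Let $d\mu=u^2dy$ and $\A=\Delta-2\nabla w\cdot\nabla$. This operator generates a symmetric Markov semigroup $T(t)$ in $L^2(\mu)$, with kernel $q_t(y,y')=k_t(y,y')/(u(y)u(y'))$. The associated diffusion $X$ never reaches $\partial\Omega$. Since $w$ is convex, Wang's inequality \cite{Wa} holds: for $g\ge0$, $\alpha>1$ and $y,z\in\Omega$,
\begin{equation}\label{wang}
(T(t)g(y))^\alpha\le T(t)g^\alpha(z)\,\exp\Big(\frac{\alpha|y-z|^2}{4(\alpha-1)t}\Big).
\end{equation}
Its proof by coupling \cite{ATW} applies here, since it uses only the monotonicity of $\nabla w$ and the absence of explosion.

If $x\in K_M$, then $\nabla w(y)\cdot(y-x)\ge-M$ in $\Omega$, and so
\begin{equation}\label{lyap}
\A|\cdot-x|^2\le2N+4M.
\end{equation}
It follows that $\A|\cdot-x|^{2n}\le C_n|\cdot-x|^{2n-2}$. By It\^o's formula and induction on $n$,
\begin{equation}\label{exit}
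\Pb_x\Big(\sup_{s\le t}|X_s-x|\ge\rho\Big)\le C_n(t/\rho^2)^n,\qquad n\ge1 .
\end{equation}

\begin{lemma}\label{ker}
Let $\Lambda\ge1$ and $\alpha>1$. For all $x\in K_M$ and $r>0$:
\begin{enumerate}
\item[(i)] $\mu(B_r(x))\asymp v(r)$;
\item[(ii)] $q_t(y,z)\asymp1/v(r)$ for $y,z\in\Omega\cap B_{\Lambda r}(x)$ and $r^2/4\le t\le r^2$;
\item[(iii)] $T(r^2)g(x)\le Cv(r)^{-1/\alpha}\|g\|_{L^\alpha(\mu)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (ii) and (iii) with $V=\mu(B_r(x))$ in place of $v(r)$. Integrating \eqref{wang} over $z\in B_r(x)$ gives
\[
T(s)g(y)\le CV^{-1/\alpha}\|g\|_{L^\alpha(\mu)},\qquad y\in\Omega\cap B_{\Lambda r}(x),\ \ s\ge r^2/8.
\]
This contains (iii). For $\alpha=2$ it yields the upper bound in (ii), and for $\alpha=3/2$ it yields $\int q_s(y,\cdot)^3d\mu\le CV^{-2}$.

By log-concavity $u(x+2a)\le e^Mu(x+a)$, so $\mu(B_{2\rho}(x))\le C\mu(B_\rho(x))$ for all $\rho$. Hence \eqref{exit} and the Cauchy--Schwarz inequality give $q_t(x,x)=\int q_{t/2}(x,\cdot)^2d\mu\ge c/V$. Now let $g=q_{t/2}(\cdot,z)$ and $T=T(t/2)$. By \eqref{wang} and H\"older's inequality,
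\[
q_t(x,z)^3\le C\big(Tg^{3/2}(y)\big)^2\le C\,Tg(y)\,Tg^2(y)\le Cq_t(y,z)V^{-2}.
\]
Taking $z=x$ we get $q_t(y,x)\ge c/V$ for all admissible $y$. A second application gives the lower bound in (ii).

It remains to prove (i). The upper bound is in \eqref{vol}. The lower bound is clear for centres in $z_0+\frac12N^{-1/2}Q$. By what we have just proved, the convex function $y\mapsto F_{r^2}(y,y)-\log v(r)$ has modulus at most $C$ in this box. It is therefore bounded below by $-C$ in $K_M\subset2NMQ$. Thus $c/V\le q_{r^2}(x,x)\le C/v(r)$.
\end{proof}

The next result shows that the level sets of $w$ are well separated in every direction.

\begin{proposition}\label{grad}
We have $|D_mw|\le C/L_m$ in $K_M$ for $m=1,\dots,N$. Consequently $K_M+cQ\subset K_{M+1}$.
\end{proposition}

\begin{proof}
Fix $x\in K_M$ and set $\psi(y)=\nabla w(x)\cdot(y-x)$, so that $\psi\le w$. Arguing by downward induction, we assume the estimate for $m>j$ and we bound $W=L_j\max_{m\le j}|D_mw(x)|$. We may suppose that $W$ is large.

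By \eqref{vol}, $\mu(B_r(x)\setminus K_{M'})\le Ce^{-M'}v(r)$. So, by Lemma \ref{ker}(i), we can fix $M'\ge M$ such that $E_r=B_r(x)\cap K_{M'}$ satisfies $|E_r|\ge cv(r)$ for all $r$. The part of $x+CQ_{L_j}$ where $|\psi|\le\eta W$ has measure at most $C\eta v(L_j)$. Since $\psi\le M'$ in $E_{L_j}$, there is $z\in E_{L_j}$ with $b:=-\psi(z)\ge cW$.

Let $x_\theta=x+\theta(z-x)$. For $1/W\le\theta\le1/4$ put $r=\theta L_j$ and $t=r^2$. By the inductive hypothesis, $|\psi|\le C\theta W$ in $E_r$. Hence $\psi\ge-\theta b/2$ in a homothetic copy of $E_r$ with centre $x$ and ratio $c$. By Lemma \ref{ker}(ii) there is a constant $\kappa>0$ such that
\[
\Pb_{x_{2\theta}}\big(\psi(X_t)\ge-\theta b/2\big)\ge2\kappa .
\]
By \eqref{exit}, Lemma \ref{ker}(ii) and \eqref{vol}, we can choose first $\Lambda$ and then $M''$ so that $E=B_{\Lambda r}(x_\theta)\cap K_{M''}$ satisfies $\Pb_{x_\theta}(X_t\in E)\ge1-\kappa$.

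The homothety $\Phi(y)=y+\frac{\theta}{1-\theta}(z-y)$ sends $x_\theta$ to $x_{2\theta}$. In $\Phi(E)$ we have $\psi\le M''-\theta b<-\theta b/2$, provided that $\theta\ge C/W$. The function $G(y,y')=k_t(y,y')u(y')$ is log-concave, and $G(x_\theta,y)\le CG(z,z)$ for $y\in E$ by Lemma \ref{ker}(ii). Therefore $G(x_{2\theta},\Phi(y))\ge e^{-C\theta}G(x_\theta,y)$ in $E$. Since $G(y,\cdot)/u(y)$ is the density of $X_t$ under $\Pb_y$, integration over $E$ gives
\[
(1-2\kappa)u(x_{2\theta})\ge e^{-C\theta}(1-\kappa)u(x_\theta).
\]
Thus $w(x_\theta)-w(x_{2\theta})\ge c$ whenever $C/W\le\theta\le c$. We sum over dyadic values of $\theta$ and use $0\le w\le M'$ on the segment $[x,z]$. This gives $\log W\le C$.

The inclusion follows from the gradient estimate in $K_{M+1}$.
\end{proof}

From now on we fix $M$, a point $x\in K_M$ and a constant $c_0\in(0,1]$ such that
\begin{equation}\label{c0}
K_M+6c_0Q\subset K_{M+1},\qquad K_{M+1}+c_0Q\subset K_{M+2}.
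\end{equation}

\subsection{Second differences of the logarithm of the kernel}
Let $r\ge c_0L_N$ and $t=r^2$. Let $j=j(r)$ be the number of indices $m\le N-1$ such that $L_m\ge r$. We set
\[
\ell_m=L_m/r,\qquad F(y,h)=F_t(y,y+h),\qquad p_0=(x,0),\qquad P_\rho=c_0(Q_\rho\times Q_r)\subset\R^{2N}.
\]
By \eqref{c0} and Lemma \ref{ker}(ii),
\begin{equation}\label{osc}
|F-\log v(r)|\le C\quad\text{in }p_0+3P_{L_1}.
\end{equation}
For $m\le i\le j$, and for a constant $c_1\le c_0$ to be chosen, define in $p_0+2P_{L_i}$
\[
d_{im}(p)=\min_{\zeta\in\mathcal Z_{im}}\delta_\zeta F(p),\qquad
\mathcal Z_{im}=\Big\{(Z,H)\in P_{L_i}:|Z-c_1L_ie_m|\le\frac{c_1L_i}{2N}\Big\},
\]
and $d_i=\max_{m\le i}d_{im}$. Since the sets $\mathcal Z_{im}$ are convex, the function $F+d_i$ is convex. By \eqref{osc}, $0\le d_i\le C$. On average $d_i$ is much smaller.

\begin{proposition}\label{mean}
The constant $c_1$ can be chosen so that
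\[
\int_{p_0+2P_{L_i}}d_i\,dp\le C\ell_i^{-2}|P_{L_i}|,\qquad i\le j.
\]
\end{proposition}

\begin{proof}
It suffices to estimate each $d_{im}$. Let $\xi=c_0L_ie_m$ and $\varphi_0=4N^2(M+2)$, and define $\tau\asymp L_i^2$ by $|\xi|^2=4\tau\varphi_0$. Consider
\[
\varphi(y)=\min_{Z\in\R^N}\Big\{\delta_Zw(y)+\frac{|Z-\xi|^2}{4\tau}\Big\},\qquad y\in\Omega .
\]
This function is continuous, because $\varphi+w$ is convex, and $0\le\varphi\le\varphi_0$. Put $\Theta(y,y')=\min\{1,\frac12d_{im}(y,y'-y)\}$ if $(y,y'-y)\in p_0+2P_{L_i}$, and $\Theta(y,y')=0$ otherwise.

\emph{Step 1.} Let $y,y'\in\Omega$, let $Z$ be the minimizer in $\varphi(y)$ and let $Z'\in\R^N$. We claim that
\begin{equation}\label{claim}
\mathcal X:=\delta_{(Z,Z')}F_t(y,y')+\delta_{Z'}w(y')+\frac{|Z-\xi|^2}{4\tau}\ge\Theta(y,y')+\varphi(y')-\frac{2\varphi_0t}{\tau}.
\end{equation}
We may assume that $\mathcal X\le\varphi_0+1$. By \eqref{cvx},
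\[
\frac12\delta_{(Z,Z')}F_t(y,y')+\frac{|Z-\xi|^2}{4\tau}\ge\frac{|Z-Z'|^2}{8t}+\frac{|Z-\xi|^2}{4\tau}\ge\frac{|Z'-\xi|^2}{4(\tau+2t)} .
\]
Hence $\mathcal X\ge\frac12\delta_{(Z,Z')}F_t(y,y')+\frac{\tau}{\tau+2t}\varphi(y')$. So it is enough to check that $\delta_{(Z,Z')}F_t(y,y')\ge d_{im}(y,y'-y)$ when $(y,y'-y)\in p_0+2P_{L_i}$.

In this case $y,y'\in K_{M+1}$, and $\varphi(y)\le\delta_\xi w(y)\le M+2$ by \eqref{c0}. Thus $|Z-\xi|\le|\xi|/(2N)$. Moreover $\delta_Zw(y)$ and $\delta_{Z'}w(y')$ are at most $C$. So $w\le C$ at $y\pm Z$ and at $y'\pm Z'$, which implies $\|Z\|+\|Z'\|\le C$. Finally $|Z-Z'|\le Cr$ by \eqref{cvx}. Therefore $(Z,Z'-Z)\in C_1P_{L_i}$ for a constant $C_1\ge1$. With $c_1=c_0/C_1$, the vector $C_1^{-1}(Z,Z'-Z)$ belongs to $\mathcal Z_{im}$, and \eqref{claim} follows.

\emph{Step 2.} We apply the Pr\'ekopa--Leindler inequality to the two functions $k_t(y\pm Z,\cdot)u$, whose integrals are $u(y\pm Z)$. After multiplication by $u(y)^{-1}e^{-|Z-\xi|^2/(4\tau)}$, it reads
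\[
\int_\Omega\Big(\sup_{Z'}e^{-\mathcal X}\Big)q_t(y,y')\,d\mu(y')\ge e^{-\varphi(y)}.
\]
Let $g=e^{-\varphi}$, so that $e^{-\varphi_0}\le g\le1$. Using \eqref{claim} and $1-e^{-\Theta}\ge\Theta/2$, we obtain
\begin{equation}\label{sub}
c\int_\Omega\Theta(y,y')q_t(y,y')\,d\mu(y')\le T(t)g(y)-g(y)+C\ell_i^{-2},\qquad y\in\Omega.
\end{equation}

\emph{Step 3.} Let $\rho=4NL_i$ and $\chi(y)=(1-|y-x|^2/\rho^2)_+^3$. This function belongs to the domain of $\A$ in $L^2(\mu)$, is supported in $\overline{B_\rho(x)}$, and satisfies $\A\chi\ge-C\rho^{-2}$ by \eqref{lyap}. Since $\int\A\chi\,d\mu=0$, we get $\|\A\chi\|_{L^1(\mu)}\le CL_i^{-2}v(L_i)$. Hence
\[
\int\chi\,(T(t)g-g)\,d\mu=\int g\,(T(t)\chi-\chi)\,d\mu\le C\ell_i^{-2}v(L_i).
\]
Now integrate \eqref{sub} against $\chi\,d\mu$. For $(y,y'-y)\in p_0+2P_{L_i}$ we have $\chi(y)\ge c$, $\Theta\ge c\,d_{im}$ and $q_t(y,y')u(y)^2u(y')^2\ge c/v(r)$. As $|P_{L_i}|\asymp v(L_i)v(r)$, the proof is complete.
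\end{proof}

We now pass from this average to a point close to $x$. This is where the dimension enters. For $N\le5$ and $i\le j$ we have $j-i\le3$, with equality only if $i=1$ and $j=4$. We set
\[
\omega_i(r)=\begin{cases}\ell_i^{-1/5},& j-i\le2,\\ \min\{\vartheta,\vartheta^{-1/4}\},& j-i=3,\end{cases}
\qquad\text{where }\ \vartheta=\frac{\ell_2\ell_3\ell_4}{\ell_1}=\frac{L_2L_3L_4}{L_1r^2}.
\]

\begin{proposition}\label{point}
Let $N\le5$. For every $i\le j$ there are $y,y'\in\Omega\cap B_{Cr}(x)$ and $Z,Z'\in\R^N$ such that
\[
\|Z\|\le C,\qquad|Z-L_ie_i|\le\frac{L_i}{2N},\qquad D^2F_{r^2}(y,y')[(Z,Z')]\le C\omega_i(r).
\]
\end{proposition}

\begin{proof}
Let $\mathcal B=p_0+P_r$.

\emph{Step 1.} We show that, for arbitrary positive numbers $\varepsilon,\varepsilon_{i+1},\dots,\varepsilon_j$, the set
\[
\mathcal E=\{p\in\mathcal B:\ d_i(p)>2\varepsilon,\ \ d_m(p)\le\varepsilon_m\text{ for }i<m\le j\}
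\]
satisfies
\begin{equation}\label{weak}
\frac{|\mathcal E|}{|\mathcal B|}\le\frac{C}{\varepsilon\ell_i^2}\prod_{m=i+1}^j\min\Big\{\ell_m,\max\Big\{1,\frac{\varepsilon_m}{\varepsilon}\Big\}\Big\}.
\end{equation}
The product is nonincreasing in $\varepsilon$. So, summing over the dyadic multiples of $\varepsilon$, we may add the condition $d_i(p)\le4\varepsilon$ to the definition of $\mathcal E$.

For $p\in\mathcal E$ consider the symmetric convex set $\Cc(p)=\{a\in P_{L_i}:\delta_aF(p)\le\varepsilon\}$. Since $F+d_i$ is convex,
\[
\tfrac12\big(d_i(p+a)+d_i(p-a)\big)\ge d_i(p)-\varepsilon\ge\varepsilon,\qquad a\in\Cc(p).
\]
So the mean of $d_i$ over $p+\frac1{16}\Cc(p)$ is at least $\varepsilon$. By Lemma \ref{cover} there are points $p_\nu\in\mathcal E$ such that the sets $p_\nu+\frac1{16}\Cc(p_\nu)$ are disjoint and the sets $p_\nu+2\Cc(p_\nu)$ cover $\mathcal E$. By Proposition \ref{mean},
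\begin{equation}\label{sums}
|\mathcal E|\le C\sum_\nu|\Cc(p_\nu)\cap P_r|,\qquad
\sum_\nu|\Cc(p_\nu)|\le\frac{C|P_{L_i}|}{\varepsilon\ell_i^2}\le\frac{C\ell_i^{\,i}\,\ell_{i+1}\cdots\ell_j}{\varepsilon\ell_i^2}|\mathcal B|.
\end{equation}

Next we use that $\Cc=\Cc(p)$ is elongated. For $m\le i$ it contains one quarter of the minimizer in $d_{im}(p)$. For $i<m\le j$ it contains $\min\{1,\varepsilon/\varepsilon_m\}$ times the minimizer in $d_{mm}(p)$. Take any $J\subset\{i+1,\dots,j\}$, let $I=\{1,\dots,i\}\cup J$, and let $\pi(Z,H)=(Z_m)_{m\in I}$. A matrix of order at most $N$ whose columns are within $1/(2N)$ of those of the identity has determinant at least $2^{-N}$. Therefore
\[
|\pi\Cc|\ge c\,r^{\#I}\,\Pi,\qquad\text{where }\ \Pi=\ell_i^{\,i}\prod_{m\in J}\ell_m\min\{1,\varepsilon/\varepsilon_m\}.
\]
Each fibre of $\pi$ meets $\Cc$ in a set of measure at most $C|\Cc|/|\pi\Cc|$, by the Rogers--Shephard inequality \cite{RS}. Hence $|\Cc\cap P_r|\le C|\Cc|/\Pi$. We insert this in \eqref{sums} and choose the best $J$. This gives \eqref{weak}.

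\emph{Step 2.} Define positive numbers $\beta_j,\beta_{j-1},\dots,\beta_1$ successively by
\[
\beta_i\ell_i^2=\prod_{m=i+1}^j\min\{\ell_m,\max\{1,\beta_m/\beta_i\}\}.
\]
The left side is increasing in $\beta_i$ and the right side is nonincreasing, so there is a unique solution. If we replace $\beta_i$ by $\beta_{i+1}$, the right side becomes $\beta_{i+1}\ell_{i+1}^2\le\beta_{i+1}\ell_i^2$. Hence $\beta_i\le\beta_{i+1}$, and
\begin{equation}\label{rec}
\beta_i\ell_i^2=\prod_{m=i+1}^j\min\{\ell_m,\beta_m/\beta_i\}.
\end{equation}
For $i=j,j-1,\dots,1$ we apply \eqref{weak} with $\varepsilon_m=A_m\beta_m$ and $2\varepsilon=A_i\beta_i$. Here the constant $A_i$ is at least $2A_m$ for all $m>i$, and is so large that $|\mathcal E|\le|\mathcal B|/(2N)$. We obtain a point $p\in\mathcal B$ such that $d_i(p)\le C\beta_i$ for all $i\le j$.

\emph{Step 3.} We prove that $\eta_i:=\beta_i\ell_i\le\omega_i(r)$. Each bound below comes from choosing one of the two entries in each factor of \eqref{rec}. First, $\beta_j=\ell_j^{-2}$ and $\eta_j=\ell_j^{-1}$.

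If $i=j-1$, then $\eta_i\le\ell_j/\ell_i$ and $\eta_i^2\le\beta_j$. Hence $\eta_i^2\le1/\ell_i$ and
\begin{equation}\label{b1}
\beta_{j-1}\le(\ell_{j-1}\ell_j)^{-1}.
\end{equation}

If $i=j-2$, then $\eta_i\le\ell_{j-1}\ell_j/\ell_i$ and $\eta_i^2\le\beta_{j-1}\ell_j\le1/\ell_{j-1}$. Hence $\eta_i^5\le1/\ell_i$.

Finally let $i=1$ and $j=4$. Then $\eta_1\le\vartheta$. Using \eqref{b1} we also have
\[
\eta_1^2\le\beta_2\ell_3\ell_4,\qquad \eta_1^3\le\ell_1\beta_2\beta_3\ell_4\le\frac{\ell_1\beta_2}{\ell_3},\qquad \beta_2^3\ell_2^2\le\beta_3\beta_4\le\frac1{\ell_3\ell_4^3}.
\]
Therefore $\eta_1^8\le\beta_2^3\ell_1^2\ell_4/\ell_3\le\vartheta^{-2}$.

\emph{Step 4.} Let $\zeta$ be the minimizer in $d_{ii}(p)$. Then
\[
\frac12\int_{-1}^1(1-|s|)\,D^2F(p+s\zeta)[\zeta]\,ds=\delta_\zeta F(p)\le C\beta_i .
\]
So $D^2F(p+s\zeta)[\zeta]\le C\beta_i\ell_i\le C\omega_i(r)$ for some $s$ with $|s|\le1/(2\ell_i)$. Since $\ell_i^{-1}P_{L_i}\subset P_r$, we have $p+s\zeta\in p_0+2P_r$. It now suffices to write $p+s\zeta=(y,y'-y)$ and $\zeta=c_1(Z,Z'-Z)$.
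\end{proof}

\section{The Harnack inequality}\label{s3}
In this section $N\le5$.

\subsection{The contribution of one scale}
Let $r\ge c_0L_N$ and $i\le j=j(r)$, and let $y,y',Z,Z'$ be given by Proposition \ref{point}. For $-r^2/2\le s\le r^2/4$, $z\in\Omega$ and $Y\in\R^N$, set $\tau=r^2/2-s$ and
\[
f(s,z)=v(r)q_\tau(z,y'),\quad a(s,z,Y)=D^2F_\tau(z,y')[(Y,Z')],\quad b(z,Y)=D^2w(z)[Y].
\]
By \eqref{cvx} and Lemma \ref{ker}(ii),
\begin{equation}\label{fa}
a\ge\frac{|Y-Z'|^2}{2r^2},\qquad |Z-Z'|^2\le Cr^2\omega_i(r),\qquad f\asymp1\ \text{ for }z\in\Omega\cap B_{Cr}(x).
\end{equation}
Since $\partial\Omega$ is smooth, $k_\tau(z,y')/u(z)$ is smooth and positive for $z\in\overline\Omega$ and $y'\in\Omega$, by Hopf's lemma. Hence
\begin{equation}\label{hopf}
b(z,Y)\le a(s,z,Y)+C_\Omega(1+|Y|^2).
\end{equation}

In the variable $z$ we have $\Delta w=|\nabla w|^2+\lambda$ and $D_\tau F_\tau=\Delta F_\tau-|\nabla F_\tau|^2-\lambda$. We differentiate these equations twice, in the directions $Y$ and $(Y,Z')$ respectively. Using $(D_s+\A)f=0$ and $\nabla\log f=\nabla w-\nabla F_\tau$, we find
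\begin{equation}\label{hjb}
\A b=\tfrac12|\nabla_Yb|^2,\qquad(D_s+\A)(fa)=\tfrac12f|\nabla_Ya|^2 .
\end{equation}
It\^o's formula now gives two facts.
\begin{enumerate}
\item[(a)] For any adapted, absolutely continuous process $Y$ with square integrable derivative, $b(X_s,Y_s)+\frac12\int^s|\dot Y|^2$ is a local submartingale.
\item[(b)] If $Y$ solves the linear equation $\dot Y=-\nabla_Ya(s,X_s,Y)$, then $(fa)(s,X_s,Y_s)+\frac12\int^sf|\dot Y|^2$ is a nonnegative local martingale, hence a supermartingale.
\end{enumerate}
The process in (a) need not be a true submartingale, because $b$ is unbounded near $\partial\Omega$. We shall deal with this by means of \eqref{hopf}.

Define
\[
U(s,z)=\min\big\{\ell_i^2,\ f(s,z)\min_Ya(s,z,Y)\big\}.
\]
Starting $Y$ at the minimizer and using (b), we see that $U(s,X_s)$ is a supermartingale, for any initial time and position. We also set
\[
\sigma(R)=\inf\{s:s+|X_s-x|^2\ge R^2\},\qquad
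\hat\omega_i(r)=\begin{cases}\ell_i^{-1/21},&j-i\le2,\\ \omega_i(r),&j-i=3.\end{cases}
\]
Note that $\omega_i\le\hat\omega_i$. Unless otherwise stated, $X$ starts from $x$ at time $0$.

\begin{lemma}\label{start}
If $\sigma=\sigma(r/8)$, then $\E\,U(\sigma,X_\sigma)\le C\hat\omega_i(r)$.
\end{lemma}

\begin{proof}
By Proposition \ref{point}, $U(-r^2/2,y)\le C\omega_i(r)$. We start $X$ from $y$ at time $-r^2/2$ and use Lemma \ref{ker}(ii). This gives
\begin{equation}\label{L1}
\int_{B_r(x)}U(s,\cdot)\,d\mu\le Cv(r)\omega_i(r),\qquad|s|\le r^2/4.
\end{equation}

Suppose that $j-i\le2$. Let $s_0=\ell_i^{-1/(10N)}r^2/128$, so that $v(r)\le C\ell_i^{1/20}v(\sqrt{s_0})$. By \eqref{exit} with $n=30N$, we have $\Pb(\sigma\le s_0)\le C\ell_i^{-3}$. We use the supermartingale property, Lemma \ref{ker}(iii) with $\alpha=21/20$, the bound $U\le\ell_i^2$ and \eqref{L1}. They yield
\begin{align*}
\E\,U(\sigma,X_\sigma)&\le C\ell_i^{-1}+T(s_0)\big(1_{B_r(x)}U(s_0,\cdot)\big)(x)\\
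&\le C\ell_i^{-1}+C\big(\ell_i^{1/20}\ell_i^{1/10}\ell_i^{-1/5}\big)^{20/21}\le C\ell_i^{-1/21}.
\end{align*}

If $j-i=3$ no loss is allowed. In the region $\{s>-r^2/2,\ s+|z-x|^2<r^2/64\}$, let $h(s,z)$ be the expectation of $U(\sigma,X_\sigma)$ for the process started from $z\in\Omega$ at time $s$. Then $0\le h\le U$ and $D_sh+\A h=0$. Since $r\le L_{N-1}$, Proposition \ref{PHI} applies with $\rho=cr$. By Lemma \ref{ker}(i) and \eqref{L1},
\[
h(0,x)\le C\inf_{\Omega\cap B_\rho(x)}U(-2\rho^2,\cdot)\le C\omega_i(r).\qedhere
\]
\end{proof}

\subsection{Proof of the Hessian estimates}

\begin{proposition}\label{upper}
We have $D^2w(x)[\xi]\le C$ for all $x\in K_M$ and $\xi\in Q$.
\end{proposition}

\begin{proof}
We construct a process $Y$ which goes from $\xi$ to $0$ at bounded cost. Let $r_n=2^nc_0L_N$, $j_n=j(r_n)$ and $\sigma_n=\sigma(r_n/4)$. Let $n_*$ be the first index with $r_{n_*}>L_1$. Put $\gamma_0=0$ and
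\[
\gamma_n=\sum_{i\le j_n}\hat\omega_i(r_n)+\Big(\frac{L_{j_n+1}}{r_n}\Big)^2,\qquad1\le n\le n_* .
\]
Here $r_n\le L_i$ for $i\le j_n$, and $L_{j_n+1}\le r_n/c_0$. Moreover $\vartheta$ is a constant multiple of $r^{-2}$. So we only have to sum geometric series, and
\begin{equation}\label{gam}
\sum_n\gamma_n\le C.
\end{equation}

\emph{Step 1.} Fix $1\le n<n_*$ and $i\le j_n$. Take $f,a,U$ and $Z^{ni}=Z$ as in the previous subsection, with $r=r_n$. We define two processes $Y^{ni}$ and $S^{ni}$ on $[\sigma_{n-1},\sigma_{n+1}]$. Note that $s\le r_n^2/4$ and $X_s\in B_{r_n}(x)$ in this interval.

If $U(\sigma_{n-1},X_{\sigma_{n-1}})=\ell_i^2$, we set $Y^{ni}=0$ and $S^{ni}=0$. Otherwise $Y^{ni}$ starts at the minimizer of $a(\sigma_{n-1},X_{\sigma_{n-1}},\cdot)$ and solves the equation in (b), and $S^{ni}_s=(fa)(s,X_s,Y^{ni}_s)$. We keep $S^{ni}$ constant after $\sigma_{n+1}$. Before $\sigma_{n-1}$ we define it as the conditional expectation of $S^{ni}_{\sigma_{n-1}}$.

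Then $S^{ni}$ is a nonnegative supermartingale. By Lemma \ref{start}, (b) and \eqref{fa},
\begin{equation}\label{cost}
S^{ni}_0+\E\int_{\sigma_{n-1}}^{\sigma_{n+1}}|\dot Y^{ni}|^2ds+r_n^{-2}\,\E\sup_s|Y^{ni}_s-Z^{ni}|^2\le C\hat\omega_i(r_n).
\end{equation}
For the last term, observe that $|Y^{ni}-Z^{ni}|^2\le Cr_n^2(U+\omega_i)$ at time $\sigma_{n-1}$. This follows from $|Z^{ni}|\le2L_i$ in the first case and from \eqref{fa} in the second. The later variation of $Y^{ni}$ is controlled by the second term.

\emph{Step 2.} The matrix $(Z^{ni}_m/L_m)_{m,i\le j_n}$ has bounded entries. It has the same determinant as $(Z^{ni}_m/L_i)_{m,i\le j_n}$, which is at least $2^{-N}$. Hence there are numbers $\alpha_{ni}$, with $|\alpha_{ni}|\le C$, such that $\sum_i\alpha_{ni}Z^{ni}$ and $\xi$ have the same first $j_n$ coordinates. Their other coordinates are bounded by $CL_{j_n+1}$. Set
\[
Y^0=\xi,\qquad Y^n=\sum_{i\le j_n}\alpha_{ni}Y^{ni}\quad(1\le n<n_*),\qquad Y^{n_*}=0.
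\]
By \eqref{cost}, on the respective intervals of definition,
\begin{equation}\label{Yn}
\E\int|\dot Y^n|^2ds+r_n^{-2}\,\E\sup_s|Y^n_s-\xi|^2\le C\gamma_n,\qquad0\le n\le n_* .
\end{equation}

\emph{Step 3.} Put $Y=\xi$ on $[0,\sigma_0]$. On $[\sigma_n,\sigma_{n+1})$, for $0\le n<n_*$, we pass from $Y^n$ to $Y^{n+1}$ by a cut-off process of the kind used in \cite{TW}. Let
\[
R=r_{n+1}/4,\qquad\varrho_s=1-R^{-2}(s+|X_s-x|^2),\qquad W=Y^n-Y^{n+1}.
\]
The process $\varrho$ equals $3/4$ at $\sigma_n$ and first vanishes at $\sigma_{n+1}$. By \eqref{lyap}, the drift of $\varrho^{-2}$ is at most $C_2R^{-2}\varrho^{-4}$. With $\kappa=1+C_2/2$, define
\[
\dot\chi=-\frac{\kappa\chi}{(R\varrho)^2},\qquad\chi_{\sigma_n}=1,\qquad Y=Y^{n+1}+\chi W.
\]
The drift of the nonnegative process $\Gamma=\chi^2|W|^2/(R\varrho)^2$ is at most
\[
-2\frac{\chi^2|W|^2}{(R\varrho)^4}+2\frac{\chi|W||\dot W|}{(R\varrho)^2}\le-\kappa^{-2}\dot\chi^2|W|^2+|\dot W|^2 .
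\]
Localization and \eqref{Yn} give $\E\int\dot\chi^2|W|^2ds\le C(\gamma_n+\gamma_{n+1})$. They also show that $\Gamma$ is almost surely bounded, so $\chi W\to0$ as $s\to\sigma_{n+1}$. Thus $Y$ is absolutely continuous on $[0,\sigma_{n_*}]$ and vanishes at $\sigma_{n_*}$. By \eqref{gam},
\begin{equation}\label{kin}
\E\int_0^{\sigma_{n_*}}|\dot Y|^2ds\le C.
\end{equation}

\emph{Step 4.} Since $b$ is a nonnegative quadratic form in $Y$, on $[\sigma_n,\sigma_{n+1}]$ we have $b(X,Y)\le b(X,Y^n)+b(X,Y^{n+1})$. Also $b(X,Y^n)\le C\sum_ib(X,Y^{ni})$ for $n\ge1$. Up to time $\sigma_1$ the process $X$ stays in $x+c_0Q$, so that $b(X,Y^0)\le C_\Omega$. By \eqref{hopf} and \eqref{fa},
\[
b(X_s,Y_s)\le C_3\sum_{n,i}S^{ni}_s+C_\Omega\Big(1+\sum_{n,i}\sup|Y^{ni}|^2\Big),
\]
where $C_3$ does not depend on $\Omega$. Therefore
\[
\Psi_s=C_3\sum_{n,i}S^{ni}_s-b(X_s,Y_s)-\frac12\int_0^s|\dot Y|^2
\]
is bounded below by an integrable random variable. It is a local supermartingale by (a), hence a supermartingale. From $\Psi_0\ge\E\Psi_{\sigma_{n_*}}$ we conclude that
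\[
D^2w(x)[\xi]\le C_3\sum_{n,i}S^{ni}_0+\frac12\,\E\int_0^{\sigma_{n_*}}|\dot Y|^2ds .
\]
The right side is at most $C$, by \eqref{gam}, \eqref{cost} and \eqref{kin}.
\end{proof}

Recall that $D^2w$ is positive definite (see \cite[Thm. 1.5]{AC}). As is usual in convexity arguments (cf. \cite{ALL,PPC}), for the lower bound we work with its inverse.

\begin{proposition}\label{lower}
Let $G=(D^2w)^{-1}$. Then $G_{ii}\le CL_i^2$ in $K_M$ for $i=1,\dots,N$.
\end{proposition}

\begin{proof}
Let $A=D^2w$. From $\A A=2A^2$ we get $\A G=-2I+2\sum_k(D_kG)A(D_kG)$. By the Cauchy--Schwarz inequality, $\A G_{ii}\ge-2+2|\nabla G_{ii}|^2/G_{ii}$. Hence $(G_{ii}(X_s)+2s)^{-1}$ is a positive local supermartingale, and
\begin{equation}\label{super}
\frac1{G_{ii}(x)}\ge\E_x\frac1{G_{ii}(X_t)+2t},\qquad t=L_i^2 .
\end{equation}

We argue by induction on $i$, for all $M$ at once. Write $y=(y',y'')\in\R^{i-1}\times\R^{N-i+1}$. Let $A''$ be the block of $A$ corresponding to $y''$, and let $V=L_i\cdots L_N$.

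If $|y'-x'|\le c_0L_i$, then $w(y',x'')\le M+1$. The slice $\Sigma=\{y'':w(y',y'')\le M+2\}$ lies in a box with sides $CL_m$, $m\ge i$, and $w=M+2$ on its boundary. So its image under $\nabla_{y''}w$ contains a box with sides $c/L_m$, and $\int_\Sigma\det A''dy''\ge c/V$. On the other hand $|\Sigma|\le CV$, and $\det A''\le CV^{-2}$ in $\Sigma$ by Proposition \ref{upper}. Therefore $\det A''\ge cV^{-2}$ on a subset of $\Sigma$ of measure at least $cV$.

At the points of this subset, Jacobi's identity, Hadamard's inequality and the inductive hypothesis give
\[
\det A=\frac{\det A''}{\det(G_{lm})_{l,m<i}}\ge c\,(L_1\cdots L_N)^{-2}.
\]
By Cramer's rule and Proposition \ref{upper}, $G_{ii}\le CL_i^2$ there. Letting $y'$ vary, we find a subset of $K_{M+2}\cap B_{CL_i}(x)$, of measure at least $cv(L_i)$, on which $G_{ii}\le CL_i^2$. By Lemma \ref{ker}(ii), the right side of \eqref{super} is at least $cL_i^{-2}$.
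\end{proof}

We can now drop the smoothness of the boundary.

\begin{theorem}\label{main}
Let $N\le5$ and $M\ge1$. There is a constant $C$, depending only on $M$, such that \eqref{two} holds for every bounded convex domain $\Omega\subset\R^N$. In particular, \eqref{H} holds with an absolute constant.
\end{theorem}

\begin{proof}
The case $N=1$ is explicit. If $N\ge2$ and $\partial\Omega$ is smooth, the assertion follows from Propositions \ref{upper} and \ref{lower}, because $G\le N\,{\rm diag}(G_{11},\dots,G_{NN})$.

In general, we exhaust $\Omega$ by smooth convex domains. The corresponding functions $w_n$ converge to $w$ in $C^2_{\rm loc}(\Omega)$, and the sets $\{w_n\le1\}$ converge to $K_1$ in the Hausdorff distance. By John's lemma, $\sum_m\xi_m^2/L_m^2$ is comparable to the square of the norm whose unit ball is $K_1-K_1$. Hence \eqref{two} passes to the limit.
\end{proof}

As a consequence, the planar results of \cite{Be2} on the behaviour of $u$ near its maximum extend to $N\le5$.

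\begin{corollary}
Let $N\le5$ and $u(0)=1$. There are absolute constants $c,C$ such that $c\sqrt\varepsilon\,Q\subset\{w\le\varepsilon\}\subset C\sqrt\varepsilon\,Q$ for $0<\varepsilon\le1$, and
\[
c\|\xi\|^2\le-D^2u(y)[\xi]\le C\|\xi\|^2,\qquad y\in\{u\ge1-c\},\ \ \xi\in\R^N.
\]
\end{corollary}

\begin{proof}
Integrating \eqref{two} from the origin gives $w(y)\asymp\|y\|^2$ and $|\nabla w(y)\cdot\xi|\le C\|y\|\|\xi\|$ in $K_1$. It remains to use $-D^2u=u(D^2w-\nabla w\otimes\nabla w)$.
\end{proof}

\section{Convex potentials and the range of dimensions}\label{s4}
Let $D\subset\R^{N-1}$ be a bounded convex domain and let $V$ be convex and Lipschitz continuous in $D$. Denote by $\phi$ the Dirichlet ground state of $-\Delta+V$, with $\max\phi=1$. It is log-concave \cite{BL}, and it belongs to $W^{3,\alpha}_{\rm loc}(D)$ for all $\alpha<\infty$. We transfer \eqref{H} to $\phi$ by a standard thin domain limit (cf. \cite{FS}).

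\begin{lemma}\label{thin}
If \eqref{H} holds with a constant $C$ for all bounded convex domains of $\R^N$, then it holds with the same constant when $u$ is replaced by $\phi$.
\end{lemma}

\begin{proof}
Let $h=\pi\varepsilon(1-\varepsilon^2V/2)$. For small $\varepsilon$ the domain $\{(y,y_N):y\in D,\ 0<y_N<h(y)\}$ is convex; let $u_\varepsilon$ be its ground state. The substitution $\psi=h^{-1/2}g(y,\theta)$, $\theta=y_N/h$, preserves the $L^2$-norm. It turns $\int(|\nabla\psi|^2-\varepsilon^{-2}\psi^2)$ into
\[
\int_{D\times(0,1)}\Big(\Big|\nabla_yg-\frac{\nabla h}{h}\Big(\frac g2+\theta g_\theta\Big)\Big|^2+\frac{g_\theta^2-\pi^2g^2}{h^2}+\big(V+O(\varepsilon^2)\big)g^2\Big)dy\,d\theta .
\]
Here $\nabla h/h=O(\varepsilon^2)$, and the second term has nonnegative integral in $\theta$. Comparison with $\phi(y)\sin\pi\theta$ shows that the normalized minimizers are bounded in $H^1_0$ and that their limit points have the form $\tilde\phi(y)\sin\pi\theta$. By lower semicontinuity, $\tilde\phi$ is a multiple of $\phi$.

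So suitable multiples of $u_\varepsilon(y,\pi\varepsilon\theta)$ converge to $\phi(y)\sin\pi\theta$ in $L^2$. These functions are log-concave. Hence the convergence is locally uniform, and the maxima converge. In particular $-\log u_\varepsilon(\cdot,\pi\varepsilon/2)\to-\log\phi$ locally uniformly. Inequality \eqref{H} can be written in terms of second differences, so it passes to the limit.
\end{proof}

\begin{corollary}
In dimension at most four, the ground states of Schr\"odinger operators with convex Lipschitz potentials in bounded convex domains satisfy \eqref{H} with an absolute constant.
\end{corollary}

Finally we check that the restrictions on the dimension are necessary.

\begin{proposition}
The previous corollary fails in dimension five. Consequently, for $N\ge6$ there is no constant $C$ such that \eqref{H} holds for all bounded convex domains of $\R^N$.
\end{proposition}

\begin{proof}
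For large $L$ let $\rho=L^{-2/5}$ and
\[
D=\{(s,y)\in\R\times\R^4:|s|<L,\ |y|<1\},\qquad V(s,y)=\max\{|y|,\rho(1+|s|/L)\}.
\]
In this proof $\lambda$ is the first eigenvalue of $-\Delta+V$ and $w=-\log\phi$. Let $(\lambda_0,\phi_0)$ be the first eigenpair of $-\Delta+|y|$ in the unit ball of $\R^4$. We have $0\le V-|y|\le2\rho\,1_{\{|y|<2\rho\}}$. So the test function $\phi_0(y)\cos(\pi s/2L)$ gives $\lambda\le\lambda_0+CL^{-2}$. Integrating by parts,
\[
\int_Dw_{ss}\phi^2=2\int_D\phi_s^2\le2(\lambda-\lambda_0)\int_D\phi^2\le CL^{-2}|\{\phi>1/2\}|,
\]
where the last step uses log-concavity. Hence $w_{ss}\le CL^{-2}$ at some point of $\{\phi>1/2\}$.

By symmetry $\phi(0)=1$. Interior estimates show that $|\nabla w|$ and $\Delta w=|\nabla w|^2+\lambda-V$ are bounded in $B_{1/2}(0)$, uniformly in $L$. In particular $B_{2\rho}(0)\subset\{\phi>1/2\}$. Since $|\nabla w_s|^2\le w_{ss}\Delta w$, we have in the sense of distributions
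\[
\phi^2V_{ss}=2\phi^2|\nabla w_s|^2-{\rm div}(\phi^2\nabla w_{ss})\le Cw_{ss}-{\rm div}(\phi^2\nabla w_{ss})\quad\text{in }B_{1/2}(0).
\]
The nonnegative measure $V_{ss}$ gives mass $c\rho^5/L$ to $\{s=0,\ |y|<\rho\}$. We test with a standard cut-off function, equal to $1$ in $B_\rho(0)$ and supported in $B_{2\rho}(0)$. This gives $c\rho^5/L\le C\rho^3\sup_{B_{2\rho}(0)}w_{ss}$, that is, $\sup_{B_{2\rho}(0)}w_{ss}\ge cL^{-9/5}$. So the constant in \eqref{H} is at least $cL^{1/5}$.

The case $N=6$ now follows from Lemma \ref{thin}. For $N>6$ it suffices to take products with a cube.
\end{proof}

\appendix
\section{Two auxiliary results}

The first result was used in Proposition \ref{point}. It is a version for convex functions of the covering property of Macbeath regions \cite{ELR}.

\begin{lemma}\label{cover}
Let $P$ be a symmetric convex body, let $F$ be convex and finite near $p_0+3P$, and let $\varepsilon>0$. Set $\Cc(p)=\{a\in P:\delta_aF(p)\le\varepsilon\}$. Every set $\mathcal E\subset p_0+P$ contains finitely many points $p_\nu$ such that the sets $p_\nu+\frac1{16}\Cc(p_\nu)$ are disjoint and the sets $p_\nu+2\Cc(p_\nu)$ cover $\mathcal E$.
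\end{lemma}

\begin{proof}
We first show that $q\in p+\frac14\Cc(p)$ implies $\Cc(p)\subset4\Cc(q)$. Subtracting an affine function, we may assume that $F\ge0=F(p)$. Then $F\le2\varepsilon$ in $p+\Cc(p)$, and so $F\le\varepsilon$ in $p+\frac12\Cc(p)$. This gives $\delta_{a/4}F(q)\le\varepsilon$ for $a\in\Cc(p)$, as claimed.

If $q\in p+\frac1{16}\Cc(p)$, it follows that $p\in q+\frac14\Cc(q)$, and hence also $\Cc(q)\subset4\Cc(p)$.

Now take a maximal family of points $p_\nu\in\mathcal E$ for which the sets $p_\nu+\frac1{16}\Cc(p_\nu)$ are disjoint. It is finite, because all the sets $\Cc(p)$ contain a fixed ball. For $p\in\mathcal E$, the set $p+\frac1{16}\Cc(p)$ meets some $p_\nu+\frac1{16}\Cc(p_\nu)$ at a point $q$. Then $\Cc(p)\subset4\Cc(q)\subset16\Cc(p_\nu)$, and so $p\in p_\nu+2\Cc(p_\nu)$.
\end{proof}

The second result was used in Lemma \ref{start}.

\begin{proposition}\label{PHI}
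Let $x\in K_M$ and $\rho\le cL_{N-1}$. Let $h$ be a bounded nonnegative solution of $D_sh+\A h=0$ in $(-3\rho^2,3\rho^2)\times(\Omega\cap B_{2\rho}(x))$. Then
\[
h(0,x)\le C\inf_{\Omega\cap B_\rho(x)}h(-2\rho^2,\cdot).
\]
\end{proposition}

\begin{proof}
We use the following theorem of Sturm \cite{St}. Consider a strongly local regular Dirichlet form on a compact space, whose intrinsic metric induces the topology. Suppose that volume doubling and the Poincar\'e inequality hold for the balls contained in an open set. Then nonnegative local weak solutions of the heat equation satisfy the parabolic Harnack inequality on such balls, with a constant depending only on the doubling and Poincar\'e constants.

We apply it, reversing time, to the closure of the form $\int|\nabla g|^2d\mu$ defined on Lipschitz functions in $\overline\Omega$. Its intrinsic metric is the Euclidean one. We have $\mu(\{{\rm dist}(\cdot,\partial\Omega)<\varepsilon\})\le C_\Omega\varepsilon^3$, so $\partial\Omega$ has zero capacity. By Caccioppoli's inequality, $h$ is then a weak solution up to $\partial\Omega$. The Poincar\'e inequality holds on each $\Omega\cap B_R(z)$ with constant $(2R/\pi)^2$, because $\mu$ is log-concave \cite{FNT}. It remains to prove that
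\begin{equation}\label{dbl}
\mu(B_{2R}(z))\le C\mu(B_R(z)),\qquad z\in\overline\Omega\cap B_{c_0L_{N-1}}(x),\ \ R>0 .
\end{equation}

The bound $w(y)\ge\|y\|/(2N)-1$ gives $\|y_Nu\|_2\le CL_N\|u\|_2$. Together with $\|u\|_2^2\le2\|y_Nu\|_2\|D_Nu\|_2$, this yields $\lambda\ge cL_N^{-2}$. So the inradius of $\Omega$ is at most $CL_N$. Also $\lambda\le CL_N^{-2}$, since $\Omega$ contains a ball of radius $L_N$.

Let $z^*=(z_1,\dots,z_{N-1},x_N)$. By \eqref{c0}, $z^*+c_0Q\subset K_{M+1}$. The convex hull of this box and $z$ contains a ball of radius $|z-z^*|/3$. Hence $|z-z^*|\le C_4L_N$. If $R\ge2C_4L_N$, then $B_R(z)\supset B_{R/2}(z^*)$, and \eqref{dbl} follows from \eqref{vol} and Lemma \ref{ker}(i).

Let $R<2C_4L_N$ and set $z_\theta=z+\theta(z^*-z)$, so that $B_{c_0\theta L_N}(z_\theta)\subset\Omega$ for $0<\theta\le1$. Take $\theta=\min\{1,2R/(c_0L_N)\}$. For each $y\in\Omega\cap B_{2R}(z)$ we can write $z_\theta=(1-\theta)y+\theta y^*$ with $y^*\in z^*+c_0Q$. By log-concavity, $u(y)\le Cu(z_\theta)$. We now apply the interior Harnack inequality a bounded number of times along the segment $[z,z_\theta]$. It shows that $u\ge cu(z_\theta)$ in a ball of radius $cR$ contained in $B_R(z)$. This proves \eqref{dbl}.
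\end{proof}

\begin{thebibliography}{99}
\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997), 265--288.
\bibitem{AC} B. Andrews, J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. \textbf{24} (2011), 899--916.
\bibitem{ATW} M. Arnaudon, A. Thalmaier, F.-Y. Wang, \emph{Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below}, Bull. Sci. Math. \textbf{130} (2006), 223--233.
\bibitem{Be1} T. Beck, \emph{The shape of the level sets of the first eigenfunction of a class of two-dimensional Schr\"odinger operators}, Trans. Amer. Math. Soc. \textbf{370} (2018); arXiv:1411.7353.
\bibitem{Be2} T. Beck, \emph{Uniform level set estimates for ground state eigenfunctions}, SIAM J. Math. Anal. \textbf{50} (2018); arXiv:1709.02462.
\bibitem{Be3} T. Beck, \emph{Localization of the first eigenfunction of a convex domain}, Comm. Partial Differential Equations \textbf{46} (2021); arXiv:1910.04905.
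\bibitem{BL} H.J. Brascamp, E.H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.
\bibitem{CF} G. Crasta, I. Fragal\`a, \emph{Power-logconcavity of the Laplacian ground state}, arXiv:2602.24093.
\bibitem{DS} E.B. Davies, B. Simon, \emph{Ultracontractivity and the heat kernel for Schr\"odinger operators and Dirichlet Laplacians}, J. Funct. Anal. \textbf{59} (1984), 335--395.
\bibitem{ELR} G. Ewald, D.G. Larman, C.A. Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika \textbf{17} (1970), 1--20.
\bibitem{FNT} V. Ferone, C. Nitsch, C. Trombetti, \emph{A remark on optimal weighted Poincar\'e inequalities for convex domains}, Rend. Lincei Mat. Appl. \textbf{23} (2012), 467--475.
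\bibitem{FS} L. Friedlander, M. Solomyak, \emph{On the spectrum of the Dirichlet Laplacian in a narrow strip}, Israel J. Math. \textbf{170} (2009), 337--354.
\bibitem{GJ} D. Grieser, D. Jerison, \emph{The size of the first eigenfunction of a convex planar domain}, J. Amer. Math. Soc. \textbf{11} (1998), 41--72.
\bibitem{Je} D. Jerison, \emph{Eigenfunctions and harmonic functions in convex and concave domains}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, Basel, 1995, 1108--1117.
\bibitem{KST} G. Khan, S. Saha, M. Tuerkoen, \emph{A priori log-concavity estimates for Dirichlet eigenfunctions}, arXiv:2501.03504.
\bibitem{PPC} \emph{Positive power concavity of the Dirichlet ground state on convex domains}, preprint, arXiv:2612.36118.
\bibitem{QSW} L. Qin, J. Sun, K. Wang, \emph{To $1/2$-logconcavity and beyond: Geometric properties of Dirichlet eigenfunctions}, arXiv:2606.03684.
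\bibitem{RS} C.A. Rogers, G.C. Shephard, \emph{Convex bodies associated with a given convex body}, J. London Math. Soc. \textbf{33} (1958), 270--281.
\bibitem{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces III. The parabolic Harnack inequality}, J. Math. Pures Appl. \textbf{75} (1996), 273--297.
\bibitem{TW} A. Thalmaier, F.-Y. Wang, \emph{Gradient estimates for harmonic functions on regular domains in Riemannian manifolds}, J. Funct. Anal. \textbf{155} (1998), 109--124.
\bibitem{Wa} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields \textbf{109} (1997), 417--424.
\end{thebibliography}

\end{document}
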